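# The diffeomorphism type of nearby Lagrangians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L\subset T^*M$ be a closed exact Lagrangian submanifold. We prove that the normal invariant of the projection $L\to M$ vanishes for every closed manifold $M$. If $M$ is simply connected of dimension $n\ge5$, we prove that the projection is homotopic to a diffeomorphism, except possibly for a Kervaire sphere summand when $n\equiv1\pmod 4$. In particular, exotic 7-spheres are distinguished by the symplectic structures of their cotangent bundles. The main step is to show that the Hatcher–Waldhausen map is split injective after completion at 2.

## 1. Introduction

Throughout, $M$ is a closed connected smooth $n$-manifold, $L\subset T^*M$ is a closed connected exact Lagrangian submanifold, and $\pi:L\to M$ is the projection.

Arnold's nearby Lagrangian conjecture predicted that $L$ is Hamiltonian isotopic to the zero section. A recent preprint [OAI] gives a counterexample, in which $L$ is still diffeomorphic to $M$. It leaves open the main topological question behind the conjecture: is $\pi$ homotopic to a diffeomorphism? In particular, does the symplectic manifold $T^*M$ determine the smooth manifold $M$?

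### Previous results

The map $\pi$ is a homotopy equivalence (Abouzaid, Kragh), and in fact a simple one [AK]. For $n\geq 5$, surgery theory leaves two obstructions. The first is the normal invariant in $[M,G/O]$. The second is an element of $L^s_{n+1}(\mathbb Z\pi_1M)$.

- For odd-dimensional homotopy spheres, Abouzaid [Ab] and Ekholm–Kragh–Smith [EKS] proved that $L=\pm M$ in $\Theta_n/bP_{n+1}$.
- For general $M$, Abouzaid, Álvarez-Gavela, Courte and Kragh [AACK] proved that the normal invariant factors through $B(G/O)$ and is 2-torsion. Porcelli and Smith [PS] proved that it is a multiple of $\eta$.

Vanishing of the normal invariant was open even for $M=S^{10}$ [AG]. The second obstruction was not known to be constrained at all; see the last remark of [AACK, §1.1]. This left open the case of Milnor's 7-spheres.

### New results

**Theorem A.** *The normal invariant of $\pi:L\to M$ is zero. Consequently $\pi\times\mathrm{id}:L\times D^3\to M\times D^3$ is homotopic to a diffeomorphism.*

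There is no hypothesis on $M$ in Theorem A.

**Theorem B.** *Let $n\ge5$, and let $\pi_1M$ be trivial or finite of odd order.*

1. *If $n\not\equiv1\pmod4$, then $\pi$ is homotopic to a diffeomorphism.*
2. *If $n\equiv1\pmod4$, then either $\pi$ or the induced map $L\#\Sigma_K\to M$ is homotopic to a diffeomorphism, where $\Sigma_K$ is the Kervaire sphere.*

*In both cases $\pi$ is homotopic to a homeomorphism.*

A symplectomorphism $T^*M'\to T^*M$ carries the zero section to a Lagrangian, which is exact if $H^1(M';\mathbb R)=0$. This gives the following.

**Corollary.** *Two closed simply connected manifolds of dimension $n\ge5$, $n\not\equiv1\pmod 4$, have symplectomorphic cotangent bundles if and only if they are diffeomorphic. In particular, the fifteen unoriented homotopy 7-spheres have pairwise non-symplectomorphic cotangent bundles.*

We do not remove the Kervaire sphere in Theorem B(2), and we do not determine the second obstruction for general fundamental groups.

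Both theorems rest on a result in algebraic K-theory. Let $\mathrm{Wh}$ be the cofibre of the unit $\mathbb S\to K(\mathbb S)$. Then $\mathcal H=\Omega^{\infty+1}\mathrm{Wh}$ is the stable smooth h-cobordism space of a point [WJR].

**Theorem C.** *The Hatcher–Waldhausen map $hw:G/O\to\mathcal H$ has a left homotopy inverse after completion at 2.*

Bökstedt [Bö] proved that $hw$ is a rational equivalence. Rognes [Ro] proved that it is 8-connected at 2, and constructed a map in the opposite direction which is an equivalence in a similar range. Theorem C holds in all degrees.

### Method

At the prime 2, $G/O$ is the product of $BSO$ and the cokernel of $J$. We split off $BSO$ using real K-theory. We split off the cokernel of $J$ using a logarithm $SG\to Q_0S^0$, analogous to the Oliver–Taylor logarithm [Ol], which we compute on elementary abelian 2-groups. Theorem A then follows from the factorization of the normal invariant in [AACK].

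For Theorem B we show that a suitable normal bordism from $L$ to $M$ has signature zero. This uses that $L$ has no double points, through a version of the duality sequence of [EES, BST] for difference functions. Difference functions in the tube setting also appear in [CP].

## 2. Tube spaces

We recall the setting of [AACK], which builds on [ACGK].

Consider the $C^1$ functions $\mathbb R^k\to\mathbb R$ that are positively homogeneous of degree 2 and have no nonzero critical point. Let $T_k$ be the union of the components of this space that contain a quadratic form. Then $\mathcal T=\coprod T_k$ is a monoid under direct sum. It contains the submonoid $\mathcal Q$ of forms $\frac12\langle Au,u\rangle$ with $A$ symmetric and orthogonal.

A *twisted tube* over a compact manifold $X$ consists of a finite ordered open cover $(X_i)$ and maps $g_i:X_i\to T_{k_i}$ and $q_{ij}:X_i\cap X_j\to\mathcal Q$, such that $g_j=g_i\oplus q_{ij}$ for $i<j$. Concordance classes of twisted tubes correspond to homotopy classes of maps from $X$ to the bar construction $B(\mathcal T,\mathcal Q)$ [AACK, Proposition 2.2].

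For $N\ge\max k_i$, the cocycle
$$o_{ij}=1_{k_i}\oplus\nabla q_{ij}\oplus1_{N-k_j}$$
defines a Euclidean vector bundle $E\to X$. The maps $\nabla g_i\oplus 1_{N-k_i}$ glue to a proper map $\theta:E\to\mathbb R^N$ of fibrewise degree $\pm1$. The class of $(E,\theta)$ in $[X,G/O]$ is the *twisted derivative*.

A *twisted generating function* consists of a twisted tube and smooth functions $F_i:X_i\times\mathbb R^{k_i}\to\mathbb R$ with $F_j=F_i\oplus q_{ij}$. The fibre gradient $\nabla F_i$ must be transverse to zero, and $\nabla F_i-\nabla g_i$ must be bounded locally over $X_i$. The fibre-critical sets then glue to a manifold with a Lagrangian immersion into $T^*X$.

A subscript $\infty$ denotes the colimit under left addition of the form $q_{1,1}=\frac12(-x^2+y^2)$. Thus $\mathcal Q_\infty\simeq\mathbb Z^2\times BO$ and $\mathcal T_\infty\simeq\mathbb Z^2\times\mathbf T$, where $\mathbf T$ is Waldhausen's stable tube space. See [AIS, §3.6] for the comparison of models. Put
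$$\mathcal B=B(\mathcal T_\infty,\mathcal Q)=\operatorname{colim}B(\mathcal T,\mathcal Q).$$
We use three known results.

**(T1)** There is a twisted generating function over $M$ whose critical manifold is $L$, with projection homotopic to $\pi$. Its twisted derivative is the normal invariant of $\pi$ [AACK, Corollary 3.34 and Theorem 1]. We write $f_L:M\to\mathcal B$ for its classifying map.

**(T2)** The twisted derivative is represented by a composite
$$d:\mathcal B\longrightarrow B(\mathcal T^{\mathrm{Top}}_\infty,\mathcal Q)\longrightarrow G/O,$$
whose second map is 2-torsion [AACK, Theorems 2 and 3]. Here $\mathcal T^{\mathrm{Top}}_\infty\simeq\mathbb Z^2\times BG$ is the space of topological tubes. The forgetful map $\mathbf T\to BG$ classifies the spherical fibration $\{g<0\}$.

**(T3)** There is a homotopy fibre sequence
$$\mathbf T\longrightarrow BG\longrightarrow\Omega^\infty\mathrm{Wh},$$
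whose second map is induced by $BG=BGL_1(\mathbb S)\to\Omega^\infty K(\mathbb S)$. The composite $BO\to\mathbf T\to BG$ is the $J$-map [Wa, §3], [WJR]; see also [AG, §3.1].

The map $hw:G/O\to\mathcal H$ is the map on homotopy fibres over $BG$ induced by $BO\to\mathbf T$. Its restriction to $G$ is therefore, up to an irrelevant sign, the loop of $BG\to\Omega^\infty\mathrm{Wh}$. The space $\mathcal H$ is simply connected and of finite type [Ro, Dw], and $hw$ is a rational equivalence [Bö].

## 3. Proof of Theorem C

In this section all spaces and spectra are completed at 2, and homology has coefficients in $\mathbb F_2$. Let $S$ be the ring spectrum $\mathbb S^\wedge_2$. We distinguish $K(\mathbb S)$ from $K(S)$. We write $Q_0$ and $SG$ for the components of $0$ and $1$ in $\Omega^\infty S$, with loop sum and composition respectively.

### 3.1. Standard facts

**(H1)** The cyclotomic trace identifies $K(S)$ with the connective cover of $TC(S)\simeq S\vee\Sigma\mathbb{CP}^\infty_{-1}$, where the first summand is the unit [BHM, Du, HM]. The spectrum $\mathbb{CP}^\infty_{-1}$ has one cell in each even dimension $\ge-2$, and its $0$-cell is attached by $\eta$. Also $\pi_1K(S)=\mathbb Z_2^\times$.

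**(H2)** The trace $\mathrm{tr}:K(\mathbb S)\to K(S)\to THH(S)\simeq S$ splits the unit. The composite $BSG\to\Omega^\infty K(\mathbb S)\to\Omega^\infty S$ sends the generator of $\pi_3BSG=\mathbb Z/2$ to $\eta^3\neq0$ [BW, Sch].

**(H3)** For a finite 2-group $P$, the ring $[BP,\Omega^\infty S]$ is $A(P)\otimes\mathbb Z_2$, where $A(P)$ is the Burnside ring [Ca]. The unit map to $KU^0(BP)=R(P)\otimes\mathbb Z_2$ sends a $P$-set to its permutation representation.

**(H4)** There are an H-map $e:G/O\to BSO_\otimes$ and a map $\gamma:BSO\to G/O$ such that $e\gamma$ is an equivalence. We normalize $e$ so that on $SG$ it sends a cohomotopy class $u$ to $\bar u\otimes\det\bar u$, where $\bar u$ is the image of $u$ in $KO$. Let $i:C\to G/O$ be the fibre of $e$, the cokernel of $J$. Then, as spaces,
$$G/O\simeq BSO\times C,\qquad Q_0\simeq SG\simeq J\times C,$$
where $J$ is the fibre of a self-map of $BSO$ [MM, Chapter 5], [May, Chapter V]. The space $C$ is simply connected and K-theory acyclic [HS]. Hence every map from $C$ to $BSO$ or to $J$ is null.

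**(H5)** The algebra $H_*(Q_0)$ is polynomial, and the classes $x_j=Q^j[1]*[-2]$, $j\ge1$, are part of a set of polynomial generators. The map $H_*(SO)\to H_*(SG)$ is injective, and $H_*(G/O)$ is the quotient Hopf algebra [MM, Chapter 6].

We also need an elementary lemma.

**Lemma 3.1.** *Let $(\alpha_j)_{j\ge1}$ be a sequence with $\alpha_j=\alpha_{j+k}$ whenever $\binom jk$ is odd. Then it is constant. Consequently, a self-map of $BSO$ that is nonzero on $\pi_2$ is an equivalence.*

*Proof.* If $k$ is the largest power of 2 dividing $j$, then $\binom jk$ is odd. Repeating the step $j\mapsto j+k$ leads from any $j$ to a power of 2, and from each power of 2 to the next. This proves the first claim.

For a self-map $f$ of $BSO$, write $f^*w_{j+1}\equiv\alpha_jw_{j+1}$ modulo decomposables. The Wu formula gives $Sq^kw_{j+1}\equiv\binom jkw_{j+k+1}$, so $(\alpha_j)$ is constant. If $\alpha_1=1$, then $f^*$ is surjective and hence bijective. ∎

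### 3.2. The factor $BSO$

**Proposition 3.2.** *There is a map $r_1:\mathcal H\to BSO$ such that $r_1\circ hw\circ\gamma$ is an equivalence.*

*Proof.* Let $\mathrm{lin}:K(\mathbb S)\to K(\mathbb R)\to KO$ be linearization, and let $\iota:S\to KO$ be the unit. The trace gives a splitting $K(\mathbb S)\simeq S\vee\mathrm{Wh}$. So $\mathrm{lin}-\iota\circ\mathrm{tr}$ factors uniquely through a map $y:\mathrm{Wh}\to KO$.

*The complexification of $y$ is zero.* Choose a ring embedding $\mathbb Z_2\subset\mathbb C$. It shows that the complexification of $\mathrm{lin}$ extends over $K(S)$. The trace also extends over $K(S)$.

Eilenberg–MacLane spectra are acyclic for mod 2 K-theory, and $\Sigma\mathbb{CP}^\infty_{-1}$ has only odd cells. Hence (H1) gives $KU^0(K(S))=\mathbb Z_2$, detected on the unit. The two extensions agree on the unit, so they are equal.

The cofibre sequence $\Sigma KO\xrightarrow{\eta}KO\to KU$ now gives a map $\rho:\mathrm{Wh}\to\Sigma KO$ with $y=\eta\rho$.

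*The map $\rho$ detects $\pi_3BSG$.* Extend the generator of $\pi_3BSG$ over the Moore space $Y=S^3\cup_2e^4$. Let $\xi:\Sigma^\infty Y\to K(\mathbb S)$ be the resulting reduced class. Since $BSG\to BGL_1(\mathbb Z)$ is null, we have $\mathrm{lin}\circ\xi=0$. By (H2), $\mathrm{tr}\circ\xi$ restricts to $\eta^3$ on $S^3$.

Suppose that $\iota\circ\mathrm{tr}\circ\xi=0$. Then $\mathrm{tr}\circ\xi$ lifts to the fibre $F$ of $S\to ko$. The restriction of the lift to $S^3$ is an element of order 2 in $\pi_3F$. But $\pi_3F\cong\mathbb Z_2$, because the real $e$-invariant is injective on $\pi_3^s$ [Ad]. This is a contradiction.

Thus $y\xi\ne0$, and so $\rho\xi\ne0$. Since $\pi_4\Sigma KO=0$, the restriction of $\rho\xi$ to $S^3$ is nonzero.

As $\mathcal H$ is simply connected, $\Omega^{\infty+1}\rho$ lifts to a map $r_1:\mathcal H\to BSO$. By (T3), $r_1\circ hw$ is nonzero on $\pi_2(G/O)=\pi_2SG=\mathbb Z/2$. Now apply Lemma 3.1. ∎

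### 3.3. A logarithm

Using (H1), define a map of spectra
$$\lambda:K(S)\longrightarrow\Sigma\mathbb{CP}^\infty_{-1}\longrightarrow\Sigma(\mathbb{CP}^\infty_+)\longrightarrow\Sigma S .$$
The second map collapses the bottom cell, and the third sends $\mathbb{CP}^\infty$ to a point. Since the $0$-cell is attached by $\eta$, the induced homomorphism $\lambda:\mathbb Z_2^\times\to\mathbb Z_2$ on $\pi_1$ has image $2\mathbb Z_2$. As $\mathbb Z_2^\times=\pm5^{\mathbb Z_2}$, we may multiply $\lambda$ by a unit and assume that
$$\lambda(5)=2 .$$

Define the H-map
$$\ell:GL_1(S)\longrightarrow\Omega^{\infty+1}K(S)\xrightarrow{\ \lambda\ }\Omega^\infty S.$$
Since $\pi_0\Sigma S=0$, the restriction of $\lambda$ to $K(\mathbb S)$ factors through $\mathrm{Wh}$. This gives a map $\lambda':\mathcal H\to Q_0$. Put $\bar\ell=\lambda'\circ hw$. By (T3), the restriction of $\ell$ to $SG$ is the composite
$$SG\longrightarrow G/O\xrightarrow{\ \bar\ell\ }Q_0 .$$

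**Lemma 3.3.** *If $P$ is a cyclic 2-group and $u\in(A(P)\otimes\mathbb Z_2)^\times$, then $\ell(u)$ is the constant $\lambda(\deg u)$.*

*Proof.* We first show that the composite of $\bar\ell$ with the unit $Q_0\to BU$ is null. By (H4), $KU^0(G/O)\cong KU^0(BSO)$. This group is detected on maximal tori, and hence on finite products $X$ of finite-dimensional complex projective spaces. For such $X$, the reduced stable cohomotopy group $\tilde\pi^0(X)$ is finite, while $KU^0(X)$ is torsion-free. So the composite is null.

Dividing $u$ by its degree, we may assume that $u$ maps to $SG$. Then $\ell(u)$ has image zero in $R(P)\otimes\mathbb Z_2$. For cyclic $P$, the map $A(P)\to R(P)$ is injective. ∎

**Lemma 3.4.** *Let $V=(\mathbb Z/2)^r$ with $r\ge2$, and let $t$ be the integer $(5^{2^{r-2}}-1)/2^r$. Then*
$$\ell(1+t[V])=(1-2^{r-1})[V]+\sum_{H\le V,\ |H|=2}[V/H]. \tag{1}$$

*Proof.* Let $P$ be a finite abelian 2-group. An automorphism $f$ of an object of $\mathrm{Fun}(BP,\mathrm{Perf}(S))$ has a class in $K_1$ of that category, and hence gives a map $\Sigma(BP_+)\to K(S)$. Composing with $\lambda$ gives an element $\ell_P(f)\in A(P)\otimes\mathbb Z_2$. For automorphisms of the trivial object $S$, this is $\ell$. The construction has three properties.

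(a) $\ell_P(fg)=\ell_P(f)+\ell_P(g)$.

(b) Induction from a subgroup corresponds to the transfer. Indeed, induction is the transfer of the $E_\infty$-monoid $(\mathrm{Perf}(S)^\simeq,\oplus)$. Both the map from this monoid to $\Omega^\infty K(S)$ and the map $\Omega^\infty\lambda$ are $E_\infty$-maps.

(c) $\ell_P(1+ba)=\ell_P(1+ab)$ whenever these maps are invertible. This follows from additivity in $K_1$ and the identity
$$\begin{pmatrix}1&0\\a&1\end{pmatrix}\begin{pmatrix}1+ba&b\\0&1\end{pmatrix}=\begin{pmatrix}1&b\\0&1+ab\end{pmatrix}\begin{pmatrix}1&0\\a&1\end{pmatrix}.$$

The free object $S[P]$ has $\pi_0\mathrm{End}(S[P])=\mathbb Z_2[P]$. The diagonal $S\to S[P]$ and the fold map $S[P]\to S$ have composites $[P]$ on $S$ and $N_P=\sum_{g\in P}g$ on $S[P]$. So for $P\ne1$ and any integer $s$, property (c) gives
$$\ell_P(1+sN_P)=\ell(1+s[P]).$$

If $|H|=2$, this and Lemma 3.3 give $\ell_H(1+2N_H)=\lambda(5)=2$. By (b), the following automorphisms of $S[V]$ therefore satisfy
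$$\ell_V(1+2N_H)=2[V/H],\qquad\ell_V(5)=2[V].$$

In $\mathbb Z_2[V]$ we have
$$5^{2^{r-1}-1}(1+tN_V)^2=\prod_{|H|=2}(1+2N_H).$$
To check this, evaluate on characters. Both sides equal $5^{2^r-1}$ on the trivial character, and $5^{2^{r-1}-1}$ on every other character.

Apply $\ell_V$ to this identity, and divide by 2 in the torsion-free group $A(V)\otimes\mathbb Z_2$. The result is (1). ∎

The important feature of (1) is that the coefficient of $[V]$ is odd.

### 3.4. The factor $C$

Let $\mathcal R$ be the quotient Hopf algebra $H_*(Q_0)/(x_1,x_2,\dots)$, and let $\phi$ be the composite
$$\phi:H_*(G/O)\xrightarrow{\ \bar\ell_*\ }H_*(Q_0)\longrightarrow\mathcal R .$$
This is a map of Hopf algebras, because $\ell$ is an H-map and $H_*(SG)\to H_*(G/O)$ is onto.

**Lemma 3.5.** *The map $\phi$ is surjective.*

*Proof.* For $V=(\mathbb Z/2)^r$, let $z_r:BV\to Q_0$ represent $[V]-2^r$. The images of the maps $z_{r*}$ generate the algebra $H_*(Q_0)$. Indeed, $H_*(Q_0)=H_*(B\Sigma_\infty)$, and the homology of a symmetric group is spanned by the images of its elementary abelian 2-subgroups [MM, Chapter 3]. Every orbit of such a subgroup is the regular orbit of one of its quotients.

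Let $\mathcal R'$ be the image of $\phi$. Call a map $X\to Q_0$ *good* if the induced map $H_*(X)\to\mathcal R$ lands in $\mathcal R'$. Good maps are closed under precomposition. They are also closed under sums and negatives, since $\mathcal R'$ is a Hopf subalgebra.

If $k$ is odd and $kf$ is good, then $f$ is good. To see this, note that multiplication by $k$ on $Q_0$ induces the identity on the indecomposables of $\mathcal R$, and hence an automorphism of $\mathcal R$. This automorphism maps $\mathcal R'$ injectively into itself. It therefore maps $\mathcal R'$ onto itself, by finite type.

The map $z_1$ is good, because its image in positive degrees is spanned by the $x_j$. Let $r\ge2$. Subtracting constants in (1) shows that
$$(1-2^{r-1})z_r+\sum_{|H|=2}z_{r-1}\circ\big(BV\to B(V/H)\big)$$
factors through $\ell|_{SG}$, so it is good. By induction every $z_r$ is good. Hence $\mathcal R'=\mathcal R$. ∎

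Let $\mathcal K\subset H_*(G/O)$ be the Hopf kernel of $\phi$. It contains every subcoalgebra on which $\phi$ vanishes in positive degrees.

Write $\mathsf p$ for Poincaré series in a variable $s$. By (H5),
$$\mathsf p(H_*(G/O))=\frac{\mathsf p(H_*Q_0)}{\prod_{j\ge1}(1+s^j)},\qquad \mathsf p(\mathcal R)=\mathsf p(H_*Q_0)\prod_{j\ge1}(1-s^j).$$
Lemma 3.5 and the Milnor–Moore theorem therefore give
$$\mathsf p(\mathcal K)=\prod_{j\ge1}(1-s^{2j})^{-1}=\mathsf p(H_*BU). \tag{2}$$

**Lemma 3.6.** *The map $e_*:\mathcal K\to H_*(BSO_\otimes)$ is injective.*

*Proof.* Let $P=\mathbb Z/4$ and $u=[P]-[P/2P]-1$. This element has degree 1, so it is a map $BP\to SG$. By Lemma 3.3, $\ell(u)=0$. Hence $\mathcal K$ contains the image of $H_*(BP)$.

Let $\omega$ be the real 2-plane bundle underlying the tautological line bundle on $\mathbb{CP}^\infty$. The real permutation representation of $u$ is the rotation representation minus 1. Thus $e(u)$ is the composite
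$$BP\longrightarrow\mathbb{CP}^\infty\xrightarrow{\ \omega-1\ }BSO_\otimes .$$
The first map is onto in homology. So $e_*\mathcal K$ contains the image of the algebra map
$$\psi:H_*(BU)=\mathrm{Sym}\,\tilde H_*(\mathbb{CP}^\infty)\longrightarrow H_*(BSO_\otimes)$$
that extends $(\omega-1)_*$. By (2), it suffices to prove that $\psi$ is injective.

The map $\psi$ is a map of Hopf algebras and commutes with Steenrod operations. Write its dual as $\psi^*w_{2j}\equiv a_jc_j$ modulo decomposables. Clearly $a_1=1$.

To find $a_2$, evaluate on the square of the generator of $H_2(BU)$. This pairs to $1$ with $c_2$ and to $0$ with $c_1^2$. So $a_2$ is the value of $w_4\big((\omega_1-1)(\omega_2-1)\big)$ on $S^2\times S^2$. Let $y_1,y_2$ be the generators of $H^2(S^2\times S^2)$. Then $w(\omega_1\otimes\omega_2)=(1+y_1+y_2)^2=1$, so
$$w\big((\omega_1-1)(\omega_2-1)\big)=(1+y_1)(1+y_2).$$
Hence $a_2=1$.

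Modulo decomposables we have
$$Sq^{2k}w_{2j+2}\equiv\tbinom jkw_{2j+2k+2},\qquad Sq^{2k}c_{j+1}\equiv\tbinom jkc_{j+k+1}.$$
Lemma 3.1, applied to $\alpha_j=a_{j+1}$, shows that every $a_j$ equals 1. Thus $\psi^*$ is onto and $\psi$ is injective. ∎

**Proposition 3.7.** *Let $r_2:\mathcal H\xrightarrow{\lambda'}Q_0\simeq J\times C\to C$. Then $r_2\circ hw\circ i$ is an equivalence.*

*Proof.* We first show that $\bar\ell\circ i$ is injective on homology. Otherwise, let $x$ be a nonzero element of least degree in its kernel. Then $x$ is primitive, so $i_*x\in\mathcal K$. Also $e_*i_*x=0$. Lemma 3.6 gives $i_*x=0$. This is impossible, since $i$ is the inclusion of a factor.

By (H4), the component $C\to J$ of $\bar\ell\circ i$ is null. So the component $C\to C$ is injective on homology. By finite type it is bijective on homology, and therefore an equivalence. ∎

*Proof of Theorem C.* By (H4), $r_1\circ hw\circ i$ is null. Hence $(r_1,r_2)\circ hw:G/O\to BSO\times C$ acts on $\pi_*BSO\oplus\pi_*C$ by a triangular matrix. Its diagonal entries are isomorphisms by Propositions 3.2 and 3.7. So it is an equivalence. ∎

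## 4. Proof of Theorem A

From now on, spaces are no longer implicitly completed.

**Proposition 4.1.** *The space $\mathcal B$ is simply connected and has finite homotopy groups. For every finite complex $X$ and every map $f:X\to\mathcal B$, the composite $d\circ f:X\to G/O$ is null.*

*Proof.* The monoid $\mathcal Q$ acts on $\mathcal Q_\infty$ and $\mathcal T_\infty$ by weak equivalences. Indeed, up to isotopy every form is a summand of a power of $q_{1,1}$, and left and right addition of $q_{1,1}\oplus q_{1,1}$ differ by a rotation of coordinates.

Therefore $B(\mathcal Q_\infty,\mathcal Q)$ and $\mathcal B$ are quasifibrations over $B\mathcal Q$, with fibres $\mathcal Q_\infty$ and $\mathcal T_\infty$ [AACK, Appendix A]. The first total space is contractible, and $\pi_0\mathcal Q_\infty=\pi_0\mathcal T_\infty$. So $\mathcal B$ is connected, and $BO\to\mathbf T\to\mathcal B$ is a fibre sequence.

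Pulling back along $\mathcal H\to\mathbf T$ gives a fibre sequence
$$G/O\xrightarrow{\ hw\ }\mathcal H\xrightarrow{\ p\ }\mathcal B .$$
The first claim follows, since $hw$ is a rational equivalence between simply connected spaces of finite type.

By (T2), the restriction of $d$ to $\mathbf T$ factors through $BG$. Since $\mathcal H$ is the fibre of $\mathbf T\to BG$, the map $d\circ p$ is null.

Completion at 2 preserves the fibre sequence. Let $r$ be the retraction given by Theorem C. Then
$$(r,p^\wedge_2):\mathcal H^\wedge_2\longrightarrow(G/O)^\wedge_2\times\mathcal B^\wedge_2$$
is an isomorphism on homotopy groups. So $p^\wedge_2$ has a section, and $d^\wedge_2$ is null.

The abelian group $[X,G/O]$ is finitely generated, and $d\circ f$ vanishes in $[X,(G/O)^\wedge_2]=[X,G/O]\otimes\mathbb Z_2$. Hence $d\circ f$ has odd order. It is also 2-torsion by (T2), so it is zero. ∎

*Proof of Theorem A.* By (T1), the normal invariant is $d\circ f_L$, which vanishes by Proposition 4.1.

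The map $\pi\times\mathrm{id}$ is thus a simple homotopy equivalence of pairs with trivial normal invariant. The inclusion $M\times S^2\subset M\times D^3$ is an isomorphism on fundamental groups. For $n\ge3$, Wall's $\pi$–$\pi$ theorem [Wall, Theorem 3.3] and the s-cobordism theorem show that $\pi\times\mathrm{id}$ is homotopic to a diffeomorphism. For $n\le2$, the map $\pi$ itself is homotopic to a diffeomorphism. ∎

## 5. The signature of a normal bordism

For a compact oriented even-dimensional manifold with an orientation-preserving action of a finite group $\Gamma$, let $\mathrm{Sign}_\Gamma\in R(\Gamma)$ denote its equivariant signature. It vanishes on boundaries and satisfies Novikov additivity [AS, §§6–7]. A tilde denotes the relevant $\Gamma$-cover.

**Theorem 5.1.** *Let $M$ be oriented and of odd dimension, with finite fundamental group $\Gamma$. Then there is a normal bordism $W\to M\times[0,1]$ from $\pi$ to $\mathrm{id}_M$ with $\mathrm{Sign}_\Gamma(\widetilde W)=0$.*

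### 5.1. Odd families

An *odd family* over a compact manifold $X$ is a Euclidean vector bundle $E\to X$ of rank $N$ with a function $D:E\times\mathbb R^N\to\mathbb R$. We require $D$ and its fibre gradient $\nabla D$ to be continuous, and we impose two conditions:

- $D(b,-a)=-D(b,a)$.
- $\nabla D-\nabla D_\infty$ is bounded, for some function $D_\infty$ of the same regularity that is fibrewise positively homogeneous of degree 2 and has no nonzero fibre-critical point.

The family is *of tube type* if each fibre function can be joined, by an odd family over an interval, to a function $\langle Ab,a\rangle$ with $A$ a linear isomorphism.

Put $\theta(b)=\nabla_aD(b,0)$. Since $D(b,0)=0$, we have $|\theta(b)|=|\nabla D(b,0)|$, so $\theta$ is proper. In the tube type case $\theta$ has fibrewise degree $\pm1$. We then orient $E$ so that this degree is $+1$.

Any odd family can be smoothed. Approximate $D$ by a smooth function with uniformly close fibre gradient, and take its odd part. The straight line from $D$ to the result consists of odd families. This can be done relative to a closed subset of $X$ near which $D$ is already smooth.

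Let $(F_i,q_{ij})$ be a twisted tube or a twisted generating function, and let $N\geq\max k_i$. Write $b=(b',b'')$ and $a=(a',a'')$ in $\mathbb R^{k_i}\times\mathbb R^{N-k_i}$, and set
$$D_i(x,b,a)=F_i(x,b'+a'/2)-F_i(x,b'-a'/2)+\langle b'',a''\rangle. \tag{3}$$
A quadratic form $q$ satisfies $q(b+a/2)-q(b-a/2)=\langle\nabla q(b),a\rangle$. Therefore $D_j(x,b,a)=D_i(x,o_{ij}b,a)$.

So the $D_i$ glue to an odd family of tube type on the bundle $E$ of §2. Locally $\theta=\nabla F_i\oplus1$, so $(E,\theta)$ represents the twisted derivative. Increasing $N$ stabilizes the pair $(E,\theta)$.

**Lemma 5.2.** *The generating function in (T1) can be chosen so that its odd family $D_L$, as a function on the total space, has no critical point with $a\ne0$.*

*Proof.* At a critical point of (3) we have $a''=b''=0$. The points $(x,b'\pm a'/2)$ are then fibre-critical for $F_i$ and have the same image in $T^*M$. So it suffices to arrange that the generated Lagrangian immersion is an embedding.

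This is asserted in [AACK, Remark 3.35]. It can also be read off from the construction in [AACK, §§3.4–3.5], as follows.

That construction starts from a Legendrian lift of $L$ lying in $\{z<0\}$. It first applies the map
$$(x,p,z)\mapsto(x,\varphi'(z)p,\varphi(z)),\qquad \varphi(z)=h(s)+zs/\alpha,\quad h'(s)=-z/\alpha .$$
Here $\alpha$ is any sufficiently large constant, and $h$ is an auxiliary function whose derivative decreases to zero on $(2,3)$ [AACK, Lemma 3.26]. The construction then applies an arbitrarily $C^1$-small perturbation and a constant rescaling [AACK, proof of Proposition 3.33].

Choose $h$ with $h'(s)=e^{-1/(3-s)}$ for $s$ slightly less than 3. Then
$$\alpha\varphi'(z)=s=3-\frac1{\log(\alpha/|z|)}.$$
As $\alpha\to\infty$, this converges to 3 in $C^1$ on compact subsets of $\{z<0\}$. So, up to a constant fibre scaling, the generated immersion is arbitrarily $C^1$-close to the embedding of $L$. It is therefore an embedding. ∎

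### 5.2. Duality

**Proposition 5.3.** *Let $X$ be a compact oriented $2m$-manifold. Let $(E,D)$ be a smooth odd family of tube type over $X$, constant along a collar of $\partial X$, with $\theta$ transverse to zero. Put $\Sigma=\theta^{-1}(0)$. Assume that:*

1. *the projection $\partial\Sigma\to\partial X$ is a homotopy equivalence;*
2. *over $\partial X$, the function $D$ has no critical point with $a\ne0$.*

*Then $\mathrm{Sign}_\Gamma(\widetilde\Sigma)=\mathrm{Sign}_\Gamma(\widetilde X)$ for every finite group $\Gamma$ and every principal $\Gamma$-cover of $X$.*

*Proof.* We use homology with real coefficients, and write $\tau(b,a)=(b,-a)$. The projection $p:\Sigma\to X$ has degree one.

*Step 1: the critical set.* Near $\{a=0\}$ we have $D=\langle\theta(b),a\rangle+O(|a|^3)$. So the critical set in $\{a=0\}$ is $\Sigma$. It is Morse–Bott of index $N$, with critical value $0$.

The other critical points form a compact set, disjoint from $\{a=0\}$ and from the collar. Choose finitely many odd, compactly supported functions with no common zero near this set. Take their supports away from $\{a=0\}$ and from a smaller collar. Add a small generic linear combination of them to $D$. By Sard's theorem, $\Sigma$ is then the entire critical set at level $0$.

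Now pass to the $\Gamma$-cover and drop the tildes. All constructions below are $\Gamma$-equivariant.

Let $K_j=\ker(p_*:H_j\Sigma\to H_jX)$. Since $p$ has degree one, $p_*$ is onto, and the intersection form on $H_m\Sigma$ is the orthogonal sum of the forms on $K_m$ and $H_mX$. By hypothesis 1, the pairing between $K_j$ and $K_{2m-j}$ is perfect. It thus suffices to find an invariant isotropic subspace of $K_m$ of half dimension.

*Step 2: a compact model.* Choose $\Lambda$ larger than $|D|$ at all fibre-critical points. As $R\to\infty$, the functions $R^{-2}D(R\,\cdot)$ converge to $D_\infty$, fibrewise in $C^1$, on the unit sphere bundle. Zero is a regular value of $D_\infty$ on each unit sphere. So for large $R$, every value in $[-\Lambda,\Lambda]$ is regular for $D$ on each fibre sphere of radius $R$.

Let $Y\subset E\times\mathbb R^N$ be the disc bundle of such a radius, containing all fibre-critical points in its interior. Put $Y^t=Y\cap\{D\le t\}$. For $t<0$, the set $Y^t$ avoids $\{a=0\}$. Capping with the Thom class of the coordinate $a$ and projecting to $X$ gives maps
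$$v:H_{j+N}(Y^s,Y^t)\longrightarrow H_j(X)\qquad(t<0,\ t\le s).$$

The pair $(Y^\Lambda,Y^{-\Lambda})$ is a fibre bundle pair over $X$. For one fibre over each component of $X$, choose a smooth deformation to a function $\langle Ab,a\rangle$. Take $\Lambda$ and $R$ large enough for these deformations as well. For the function $\langle Ab,a\rangle$, the Thom class is a basis for the cohomology of the fibre pair. The same therefore holds for $D$. By the Leray–Hirsch theorem,
$$v:H_{j+N}(Y^\Lambda,Y^{-\Lambda})\xrightarrow{\ \cong\ }H_j(X). \tag{4}$$

Use $(\theta,a)$ as normal coordinates near $\Sigma$, and let $\Delta$ be a small normal disc in $\{\theta=-a\}$. The function $D$ is negative on $\Sigma\times(\Delta\setminus0)$. For a cycle $x$ in $\Sigma$, put $\hat x=x\times\Delta$.

Choose $\varepsilon>0$ so small that $\Sigma\times\partial\Delta\subset Y^{-\varepsilon}$ and $0$ is the only critical value in $[-\varepsilon,\varepsilon]$. Apply Morse–Bott theory with a gradient-like vector field tangent to the boundary faces of $Y$. It shows that $x\mapsto\hat x$ is an isomorphism
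$$H_j(\Sigma)\cong H_{j+N}(Y^\varepsilon,Y^{-\varepsilon}).$$
Under this isomorphism $v=\pm p_*$.

The discs $\Delta$ and $\tau\Delta$ meet transversely at their centres. Hence, for $m$-cycles $x$ and $x'$,
$$\hat x\cdot\tau\hat x'=\pm\,x\cdot x', \tag{5}$$
with a sign depending only on $m$ and $N$. Here and below, intersection numbers are taken in $E\times\mathbb R^N$, after pushing chains away from $\partial X$ along the collar.

*Step 3: an exact sequence.* Put
$$Z^+_j=H_{j+N}(Y^\Lambda,Y^\varepsilon),\qquad Z^-_j=H_{j+N}(Y^{-\varepsilon},Y^{-\Lambda}),\qquad V_j=H_{j+N}(Y^\Lambda,Y^{-\varepsilon}).$$
By (4) and the sequence of the triple $(Y^\Lambda,Y^{-\varepsilon},Y^{-\Lambda})$, the boundary map identifies $\ker(v:V_j\to H_jX)$ with $Z^-_{j-1}$.

The triple $(Y^\Lambda,Y^\varepsilon,Y^{-\varepsilon})$ gives an exact sequence
$$\cdots\to Z^+_{j+1}\to H_j\Sigma\to V_j\to Z^+_j\to\cdots .$$
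The groups $H_j\Sigma$ and $V_j$ map compatibly onto $H_jX$. Passing to the kernels of these maps gives an exact sequence
$$\cdots\to K_{m+1}\to Z^-_m\to Z^+_{m+1}\to K_m\to Z^-_{m-1}\to Z^+_m\to K_{m-1}\to\cdots . \tag{6}$$
Let $I\subset K_m$ be the image of $Z^+_{m+1}$. Equivalently, $I=\ker(H_m\Sigma\to V_m)$. This subspace is $\Gamma$-invariant.

*Step 4: $I$ has half dimension.* Let $Y'=Y\cap\{\varepsilon\le D\le\Lambda\}$. This is a compact oriented manifold with corners, of dimension $2m+2N$. Its boundary consists of a bottom $\{D=\varepsilon\}$, a top $\{D=\Lambda\}$, and a side.

The function $D$ has no critical point on any stratum of the side. On the sphere bundle this follows from the choice of $R$, and over $\partial X$ it is hypothesis 2. So the side is a product with $[\varepsilon,\Lambda]$. Lefschetz duality then gives
$$Z^+_j=H_{j+N}(Y',\text{bottom})\cong H^{2m-j+N}(Y',\text{top}).$$
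The involution $\tau$ identifies the last group with the dual of $Z^-_{2m-j}$.

It follows that the terms of (6) at equal distances from $K_m$ have equal dimensions. Only finitely many terms are nonzero. Taking alternating sums, we see that the maps into and out of $K_m$ have equal rank. Hence $\dim I=\frac12\dim K_m$.

*Step 5: $I$ is isotropic.* Let $x,x'\in I$. Since $x'$ maps to zero in $Z^-_{m-1}$, there is a chain $c$ in $Y^{-\varepsilon}$ such that $z=\hat x'+c$ has boundary in $Y^{-\Lambda}$. The chain $\tau z$ lies in $\{D\ge0\}$, and its boundary lies in $\{D\ge\Lambda\}$.

Choose $\Lambda'<\Lambda$ above all critical values. Intersection with $\tau z$ is a well-defined functional on $H_{m+N}(Y^{\Lambda'},Y^{-\varepsilon})\cong V_m$. Since $\hat x$ vanishes in $V_m$, we get $\hat x\cdot\tau z=0$.

The chain $\tau c$ lies in $\{D\ge\varepsilon\}$, so it is disjoint from $\hat x$. Thus $\hat x\cdot\tau\hat x'=0$, and (5) gives $x\cdot x'=0$. ∎

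### 5.3. Proof of Theorem 5.1

A *trivialization* of $(E,\theta)$ will mean a homotopy $\Theta$ from $\theta$ to a fibrewise linear isomorphism, through fibrewise based maps of one-point compactifications. After stabilization, a trivialization exists exactly when the class of $(E,\theta)$ in $[X,G/O]$ is zero.

*Construction of $W$.* By Proposition 4.1, $\mathcal B$ has the weak homotopy type of a CW complex of finite type. Let $U$ be a compact manifold thickening of its $(n+2)$-skeleton. Then $f_L$ factors up to homotopy through a map $f:M\to U$.

By compactness, the map $U\to\mathcal B$ and this homotopy factor through one stage $B(\mathcal T,\mathcal Q)$ of the colimit. Passing to that stage adds copies of $q_{1,1}$ to the generating function of $L$. This does not affect Lemma 5.2.

Apply (3) with $N$ large. We obtain an odd family $(E_U,D_U)$ of tube type over $U$. We also obtain such a family over $M\times[0,1]$, constant near the ends, that joins $f^*(E_U,D_U)$ to $(E_L,D_L)$.

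By Proposition 4.1, the pair $(E_U,\theta_U)$ has a trivialization $\Theta_U$ once $N$ is large enough. Extend $f^*\Theta_U$ over the cylinder $M\times[0,1]$. At the far end this gives a trivialization $\Theta_L$ of $(E_L,\theta_L)$, which we may take transverse to zero. Put
$$W=\Theta_L^{-1}(0)\subset E_L\times[0,1].$$
This is a compact submanifold with framed normal bundle. Its two ends are $L=\theta_L^{-1}(0)$ and the zero section $M$. So $W$ is a normal bordism from $\pi$ to $\mathrm{id}_M$.

*Its signature.* The rational homology of $U\times B\Gamma$ vanishes in degrees $1,\dots,n+1$. Since $n$ is odd, it follows that
$$\Omega_n^{SO}(U\times B\Gamma)\otimes\mathbb Q=0 .$$
Map $M$ to $U\times B\Gamma$ by $f$ and by the classifying map of the universal cover. For some $k\ge1$, the disjoint union of $k$ copies of $M$ bounds an oriented manifold $X_0$ over $U\times B\Gamma$.

Pull back $(E_U,D_U)$ and $\Theta_U$ to $X_0$. To each of the $k$ boundary components, attach the cylinder above with its odd family and its trivialization. We obtain a manifold $X$ with an odd family $(E,D)$ of tube type and a trivialization $\Theta$. On every boundary component these restrict to $(E_L,D_L)$ and $\Theta_L$.

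Keeping everything fixed near $\partial X$, smooth $D$. Make $\theta$ transverse to zero by adding terms $\chi\cdot\langle w,a\rangle$, where $\chi$ is a compactly supported cutoff that is even in $a$, and $w$ is a small generic vector. Adjust $\Theta$ by the resulting homotopy of $\theta$, and make it transverse to zero as well.

Then $\Theta^{-1}(0)$ is a compact oriented manifold over $B\Gamma$. Its boundary is the union of $\Sigma=\theta^{-1}(0)$, of $-X$, and of $k$ equally oriented copies of $W$. Novikov additivity gives
$$k\,\mathrm{Sign}_\Gamma(\widetilde W)=\pm\big(\mathrm{Sign}_\Gamma(\widetilde\Sigma)-\mathrm{Sign}_\Gamma(\widetilde X)\big).$$

The hypotheses of Proposition 5.3 hold, because $\pi$ is a homotopy equivalence and because of Lemma 5.2. So the right-hand side is zero. Since $R(\Gamma)$ is torsion-free, $\mathrm{Sign}_\Gamma(\widetilde W)=0$. ∎

## 6. Proof of Theorem B

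Let $\Gamma=\pi_1M$. It has odd order, so $M$ is orientable. We use the following calculations of Bak and Wall for groups of odd order; see [HT]. For $\Gamma=1$ they are the classical calculations of Kervaire and Milnor.

- $L^s_j(\mathbb Z\Gamma)=0$ for odd $j$.
- For $j\equiv0\pmod4$, the multisignature is injective on $L^s_j(\mathbb Z\Gamma)$.
- For $j\equiv2\pmod4$, its kernel is the summand $L_j(\mathbb Z)=\mathbb Z/2$.

The map $\pi$ is a simple homotopy equivalence [AK]. By Theorem A there is a normal bordism $W$ from $\pi$ to $\mathrm{id}_M$. Let $\sigma(W)\in L^s_{n+1}(\mathbb Z\Gamma)$ be its surgery obstruction. If $\sigma(W)=0$, surgery turns $W$ into an s-cobordism over $M$. Since $n\ge5$, the map $\pi$ is then homotopic to a diffeomorphism.

If $n$ is even, the obstruction group is zero.

If $n$ is odd, choose $W$ as in Theorem 5.1. The multisignature of $\sigma(W)$ is
$$\mathrm{Sign}_\Gamma(\widetilde W)-\mathrm{Sign}_\Gamma(\widetilde M\times[0,1])=0.$$
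For $n\equiv3\pmod4$ this gives $\sigma(W)=0$.

For $n\equiv1\pmod4$ it gives $\sigma(W)\in L_{n+1}(\mathbb Z)=\mathbb Z/2$. If this element is nonzero, take the boundary connected sum of $W$ with the Kervaire plumbing along the end $L$. This kills the obstruction and replaces $L$ by $L\#\Sigma_K$.

Finally, the collapse map $L\#\Sigma_K\to L$ is homotopic to a homeomorphism. So in every case $\pi$ is homotopic to a homeomorphism. ∎
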